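# Flat edges of planar limit shapes come only from oriented percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all flat edges of the limit shape of first-passage percolation on $\mathbb Z^2$, for every i.i.d. weight law with finite mean. The only ones are those of Durrett and Liggett, which arise when the minimal weights percolate in the oriented sense. In particular the limit shape is strictly convex for every continuous law with finite mean. The same proof gives strict concavity of the shape function of the general corner growth model outside its percolation cone.

## 1. Results

**First-passage percolation (FPP).** Give the edges of $\mathbb Z^2$ i.i.d. weights $t_e\ge0$, and let $\tau(x,y)$ be the least total weight of a path from $x$ to $y$. Assume
$$\mathbb E t_e<\infty,\qquad \mathbb P(t_e=0)<1/2. \tag{1}$$
Then $\mu(x)=\lim_n\tau(0,\lfloor nx\rfloor)/n$ is a norm, and its unit ball $\mathcal B$ is the limit shape. (If the second condition fails, $\mu\equiv0$.) Let $a=\operatorname{ess\,inf}t_e$, and let $\vec p_c$ be the threshold of oriented bond percolation.

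**Theorem 1.** *Assume (1). If $\partial\mathcal B$ contains a nondegenerate segment, then $\mu(x)=a|x|_1$ on that segment. Hence $\mathcal B$ is strictly convex unless $a>0$ and $\mathbb P(t_e=a)>\vec p_c$, and in that case it has exactly four flat edges.*

The last sentence follows from the preceding one by [Mar, Thm 1.3]. That theorem says that for $a>0$, the set $\partial\mathcal B\cap\{\mu=a|\cdot|_1\}$ meets each quadrant in the empty set, a point, or a nondegenerate segment, according as $\mathbb P(t_e=a)$ is below, equal to, or above $\vec p_c$.

**Last-passage percolation (LPP).** Give the vertices i.i.d. weights $\omega_x$. Let $G(x,y)$ be the largest weight of an up-right path from $x$ to $y$, last vertex excluded, and let $g(x)=\lim_n G(0,\lfloor nx\rfloor)/n$.

**Theorem 2.** *Assume $\omega_0$ is bounded below and $\mathbb E|\omega_0|^{p_0}<\infty$ for some $p_0>2$. If $g$ is affine on a nondegenerate subsegment of $[e_1,e_2]$, then $\operatorname{ess\,sup}\omega_0<\infty$ and $g=\operatorname{ess\,sup}\omega_0$ on that subsegment.*

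So $g$ is strictly concave on $[e_1,e_2]$ unless the top of the support is an atom with mass above the oriented site percolation threshold (see [JRS, §2.3]).

### Previous results

Strict convexity for continuous laws is a long-standing conjecture; see [ADH]. Durrett and Liggett [DL] found the flat edges and Marchand [Mar] located them exactly. Auffinger and Damron [AD] proved differentiability at their endpoints. These results do not exclude further flat edges.

The best result on strict convexity known to me is the September 2026 manuscript of OpenAI [O], which proves it for **exponential** weights. (I have not been able to consult the later manuscript [AB] on curvature and variance, and make no comparison with it.) For LPP, strict concavity is classical for exponential and geometric weights. Janjigian, Rassoul-Agha and Seppäläinen [JRS] prove differentiability for general weights, and announce a paper on strict concavity as in preparation.

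Theorem 1 replaces a single law by all laws with finite mean, including atomic and singular ones, and gives a necessary and sufficient condition. Theorem 2 does the same for LPP under the standing assumptions of [GRS].

### Method and credit

The starting point is the idea of Georgiou, Rassoul-Agha and Seppäläinen [GRS]: first construct a stationary cocycle that recovers the weights, then compare it with true passage times by planar path crossing. Its FPP counterpart is due to Damron and Hanson [DH]. On a flat edge, one cocycle serves a whole cone of directions and assigns each path a nonnegative cost.

Our overall scheme is the one outlined in [O] for exponential weights: localize the cocycle, bound the savings from shortcuts, extract cheap crossings from geodesics aimed at the ends of the edge, and deduce a contraction of the mean cost. There, contraction by a fixed factor contradicts a constant lower bound. Here we prove contraction by an *arbitrarily small* factor over a fixed ratio of scales, with no regularity of the law. A polynomial lower bound then suffices, and that bound holds for every law outside the percolation cone. No result of [O] or [JRS] is used in the proofs.

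### Quoted results

* **(Q1)** [CD, K, M2] Almost surely $\tau(0,x)=\mu(x)+o(|x|)$ on $\mathbb Z^2$, and $G(0,x)=g(x)+o(|x|)$ on $\mathbb Z_+^2$. Along lattice rays the convergence also holds in $L^1$. The function $g$ is concave and continuous on $\mathbb R_+^2$.
* **(Q2)** [K, Prop. 5.8] Under (1), the probability that some self-avoiding path from $0$ with at least $k$ edges has weight below $ck$ is at most $Ce^{-ck}$. In particular geodesics exist.
* **(Q3)** [DK, Prop. 1.1] Under (1), $\mathbb E\tau(0,x)\le\mu(x)+C(|x|_1\log|x|_1)^{1/2}$ for $|x|_1>1$. The hypothesis $\mathbb E\min(t,t')^2<\infty$ of [DK] holds because $\min(t,t')^2\le tt'$.
* **(Q4)** [BK; Mar, Thm 1.5] Let $t_e\le\hat t_e$ have different laws, both satisfying (1). Then $\mu(x)<\hat\mu(x)$ for $x$ outside the percolation cone of $\hat t$, that is, whenever $\hat\mu(x)>(\operatorname{ess\,inf}\hat t_e)|x|_1$.
* **(Q5)** [M1] Let $X_z\ge0$, $z\in\mathbb Z^2$, be i.i.d., and let $N_k$ be the largest sum of the $X_z$ over a connected set of $k$ sites containing $0$. Almost surely $\limsup N_k/k\le C\int_0^\infty\mathbb P(X_0>s)^{1/2}ds$. This is at most $C_p\|X_0\|_p$ for $p>2$.
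* **(Q6)** [GRS, Thm 5.2] For nondegenerate weights as in Theorem 2, let $g$ be differentiable at an interior direction $\xi$. On an extended probability space there is a stationary, integrable, additive $B^\xi$ with $\mathbb EB^\xi(x,y)=\nabla g(\xi)\cdot(y-x)$ and $\omega_x=\min_iB^\xi(x,x+e_i)$.

## 2. Setup

We treat both models together. In LPP, add a constant so that $\omega\ge0$. There "path" means up-right path, a step from $x$ has weight $t=-\omega_x$, and we put $\tau=-G$, $\mu=-g$ and $a=-\operatorname{ess\,sup}\omega_0\ge-\infty$. In both models $t(\pi)$ is the weight of the path $\pi$, and $\mathcal F(S)$ is generated by the weights inside $S\subset\mathbb R^2$.

Suppose the theorem fails. Then there is a linear function $\lambda\le\mu$ such that $\{\mu=\lambda\}$ is the cone spanned by two independent vectors $\zeta,\eta$, and $\mu>a|\cdot|_1$ somewhere in this cone. Choose independent $u_1,u_2\in\mathbb Z^2$ in the interior of the cone with
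$$\mu(u_1)>a|u_1|_1. \tag{2}$$

From now on, coordinates refer to the basis $(u_1,u_2)$, and distances to the maximum norm $\|\cdot\|$ in these coordinates. Multiply $u_1,u_2$ by an integer so that lattice edges have length at most $1$, and normalize $\|\zeta\|=\|\eta\|=1$. Put
$$\Lambda=\mathbb Zu_1+\mathbb Zu_2,\qquad v=u_1+u_2,\qquad Q(z,r)=\{x:\|x-z\|\le r\}.$$
The scales $n,m,\rho$ are always large powers of two. Constants $C,c>0$ do not depend on the scale. We write $\operatorname{osc}$ for maximum minus minimum.

**Crossings.** A *tube* is a parallelogram with a marked direction parallel to two of its sides. A *crossing* is a path that stays between the lines of those two sides, starts at or behind the rear side, ends at or beyond the front side, and has its other vertices strictly between these last two. A path *crosses* the tube if it contains a crossing. We use two elementary facts.

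* A crossing contains edge-disjoint crossings, in order, of any full-width subtubes separated by more than one lattice step.
* Crossings of one parallelogram in two transverse directions share a vertex.

Optimal paths are chosen self-avoiding, with ties broken by a translation-invariant rule.

An *$n$-rectangle* $R$ of length $|R|=\ell$ is a row or column of $\ell$ cells ("squares") of the lattice $n\Lambda$. Its direction is $u_1$ for a row and $u_2$ for a column.

The next proposition contains everything specific to the model. It is proved in Section 7. In (d) and (e), $\xi\in\{\zeta,\eta\}$ and $\gamma$ is a geodesic from $0$ to $\lfloor T\xi\rfloor$. "With high probability" refers to $T\to\infty$ with all scales fixed.

**Proposition 3.**

**(a)** *On an extended probability space there is an integrable, additive $B(x,y)$, jointly stationary with the weights, with $\mathbb EB(x,y)=\lambda(y-x)$. Every path $\pi$ from $x$ to $y$ has*
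$$\operatorname{cost}(\pi):=t(\pi)-B(x,y)\ge0,$$
*and from every vertex there are zero-cost paths reaching arbitrarily far.*

*Let $\operatorname{cost}(U)$ be the least cost of a crossing of a tube $U$, and put*
$$q(n)=\sup\{\mathbb E\operatorname{cost}(R)/|R|:\ R\text{ an $n$-rectangle}\}.$$

**(b)** *$q(n)\le Cn^\beta$ for some $\beta\in(1/2,1)$.*

**(c)** *$q(n)\ge n^{-3}$ for all large $n$.*

**(d)** *Let $p>2$ and let $\rho$ be large. Let $Y_z\ge0$, $z\in\rho\Lambda$, be identically distributed, with $Y_z$ measurable for $\mathcal F(Q(z,40\rho))$. With high probability the following holds. For every family of edge-disjoint subpaths $\gamma_j$ of $\gamma$, where $\gamma_j$ starts in $Q(z_j,\rho)$ and has endpoints at least $\rho/2$ apart,*
$$\textstyle\sum_jY_{z_j}\le C_p\|Y_0\|_p\,T/\rho .$$

**(e)** *Fix $\varepsilon>0$ and let $\rho$ be large. With high probability $\gamma$ contains at least $T/(2\rho)$ edge-disjoint* straight *subpaths. A subpath starting at $y$ is straight if it stays within $\varepsilon\rho$ of $[y,y+\rho\xi]$ and ends within $\varepsilon\rho$ of $y+\rho\xi$.*

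Define
$$F(x)=B(0,x)-\lambda(x),\qquad q^*(n)=\sup_{k\ge0}2^{-\beta k}q(2^kn).$$
The field $F$ has stationary centered increments. Also $0<q^*(n)<\infty$ and $q^*(2^kn)\le2^{\beta k}q^*(n)$.

We will find a fixed $K_0$ with $q(K_0n)=o(q^*(n))$, and this will contradict (c).

## 3. The cocycle is almost local

Choose a crossing $\pi_R$ of every $n$-rectangle $R$. The *network* $\mathcal N$ of this choice is the union, over all $R$ of length $10$, of the vertices of $\pi_R$ lying in the middle six squares of $R$.

**Lemma 4.** *(i) Every lattice path, up-right or not, meets $\mathcal N$ by the time it first reaches distance $4n$ from its start. In particular every box of radius $5n$ meets $\mathcal N$.*

*(ii) Let $x,y\in\mathcal N$, with both coordinates of $y-x$ at least $30n$. Then some path from $x$ to $y$ consists of at most five subpaths of crossings $\pi_R$. All these $R$ lie within $20n$ of the coordinate rectangle spanned by $x$ and $y$.*

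*Proof.* (i) Take $z\in n\Lambda$ within $n/2$ of the start. In units of $n$ around $z$, consider the rows $[-5,5]\times[1,2]$ and $[-5,5]\times[-2,-1]$, and their transposes. Their chosen crossings contain crossings of the central four squares. These four paths lie in $\mathcal N\cap Q(z,3n)$, and their union contains a circuit around $Q(z,n/2)$.

(ii) Let $x$ and $y$ lie in the middle parts of $\pi_R$ and $\pi_{R'}$. After $x$, the path $\pi_R$ crosses the last square $S$ of $R$. Before $y$, the path $\pi_{R'}$ crosses the first square $S'$ of $R'$. Join $S$ to $S'$ by a staircase of two or three rectangles of length at least $3$, the first perpendicular to $R$ and the last perpendicular to $R'$, with consecutive ones sharing an end square. Switch crossings in the shared squares. ∎

**Lemma 5.** *There is a translation-covariant, centered field $\varphi_n$ on $\mathbb Z^2$, with $\varphi_n(x)$ measurable for $\mathcal F(Q(x,101n))$, such that $\Psi_n=F-\varphi_n$ satisfies*
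$$\mathbb E\operatorname{osc}_Q\Psi_n\le C_\ell\, q(n),\qquad \mathbb E\max_Q|\varphi_{2n}-\varphi_n|\le C_\ell\, q^*(n) \tag{3}$$
*for every box $Q$ of radius $\ell n$.*

*Proof.* For finite random families write $U\approx V$ if $\mathbb E\max_i|U_i-V_i|\le Cq(n)$. Conditional expectation preserves this relation. Say that $U$ is *determined by* $S$ if $U\approx\mathbb E[U|\mathcal F(S)]$; equivalently, $U\approx V$ for some $\mathcal F(S)$-measurable $V$. Put $N_z=Q(z,100n)$.

*Step 1. For $z\in n\Lambda$, the increments of $F$ within $Q(z,2n)$ are determined by $N_z$.*

Take $z=0$. Let $(t',B')$ be a conditionally independent copy of $(t,B)$ given $\mathcal F(N_0)$. Fix a row $R$ and a column $R'$ of length $10$ with the same last square $S$, located at $60nv$.

Let $x,y\in Q(0,2n)$. From $x$, follow a zero-cost path to the network of least-cost crossings. By Lemma 4(ii), continue to the middle part of $\pi_R$, and then follow $\pi_R$ across $S$. Do the same from $y$, using $B'$ and $R'$. The two paths stay in $N_0$ and meet at some vertex $w$. Call them $\pi$ and $\pi'$ up to that vertex.

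Put $D=F-F'$. Since $t=t'$ on $N_0$,
$$D(x)-D(w)=\operatorname{cost}(\pi)-\operatorname{cost}'(\pi)\le\operatorname{cost}(\pi),$$
and likewise $D(w)-D(y)\le\operatorname{cost}'(\pi')$. So $\operatorname{osc}_{Q(0,2n)}D$ is at most five times the sum of $\operatorname{cost}+\operatorname{cost}'$ over the boundedly many $n$-rectangles in $N_0$. Its mean is at most $Cq(n)$. Averaging over the copy proves the claim.

*Step 2.* The weights are independent, so conditioning on $\mathcal F(S)$ and then on $\mathcal F(S')$ is the same as conditioning on $\mathcal F(S\cap S')$. Hence a family determined by $S$ and by $S'$ is determined by $S\cap S'$.

Put $w_z=z+1000nv$ and $U^z=(F(x)-F(w_z))_{x\in Q(z,2n)}$. Summing Step 1 along either of the two L-shaped routes from $z$ to $w_z$ shows that $U^z$ is determined by the $100n$-neighborhood of that route. These two neighborhoods intersect in $N_z\cup N_{w_z}$, so this set determines $U^z$.

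*Step 3.* For $x$ in the half-open square of $n\Lambda$ with lower-left corner $z$, define $\varphi(x)=\mathbb E[U^z_x|\mathcal F(N_z)]$. Let $S=Q(0,102n)$ and $z\in n\Lambda\cap Q(0,2n)$. Step 2 gives
$$\mathbb E[U^z|\mathcal F(S)]\approx\mathbb E[U^z|\mathcal F(N_z)].$$
The variable $F(w_z)-F(w_0)$ is centered and is determined by $N_{w_0}$, which is disjoint from $S$. Its conditional mean given $\mathcal F(S)$ is therefore $\approx0$. So, as families indexed by $x,y\in Q(0,2n)$,
$$\varphi(x)-\varphi(y)\approx\mathbb E[F(x)-F(y)|\mathcal F(S)]\approx F(x)-F(y).$$
Chaining overlapping boxes gives the first bound of (3) for $F-\varphi$.

Let $\varphi_n$ be the average of these fields $\varphi$ over the finitely many $\mathbb Z^2$-translates of the lattice $n\Lambda$. It is covariant, and the bound persists by convexity.

Finally, $f=\varphi_{2n}-\varphi_n=\Psi_n-\Psi_{2n}$ has mean oscillation at most $C_\ell q^*(n)$ on $Q$. The values $f(x)$ and $f(x+500nv)$ are independent and centered, so
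$$\mathbb E|f(x)|\le\mathbb E|f(x)-f(x+500nv)|\le Cq^*(n).$$
This gives the second bound. ∎

## 4. A local network and its shortcuts

From now on $m=2^{11}n$, $\varphi=\varphi_n$ and $\Psi=\Psi_n$. The *reduced weight* of a path $\pi$ from $x$ to $y$ is
$$\tilde t(\pi)=t(\pi)-\lambda(y-x)-\varphi(y)+\varphi(x)=\operatorname{cost}(\pi)+\Psi(y)-\Psi(x). \tag{4}$$
It is additive. Unlike the cost, it depends only on the weights within $101n$ of $\pi$.

The *excess* of a path is the largest reduced weight of a subpath, trivial subpaths included. Let $\operatorname{ex}(R)\ge0$ be the least excess of a self-avoiding crossing of $R$. For $z\in m\Lambda$, let $\mathcal M(z)$ be the supremum of $\operatorname{ex}(R)/|R|$ over all $m$-rectangles $R$ containing the square with lower-left corner $z$.

**Lemma 6.** $\|\mathcal M(z)\|_4\le Cq(n)$.

*Proof.* It suffices to treat rows and $z=0$. The strip $\mathbb Ru_1+[0,m]u_2$ contains five infinite rows of $n\Lambda$-squares at mutual distance at least $300n$. Fix one of them. For an interval $I=[i,k]$ with integer endpoints $i<k$, let $R_I$ be the part of this row with first coordinate in $mI$. Put
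$$w(I)=\operatorname{cost}(R_I)+\sum_{j=i}^k\operatorname{osc}_{Q(jmu_1,2m)}\Psi .$$
By (4) and (3), $\operatorname{ex}(R_I)\le w(I)$ and $\mathbb Ew(I)\le C|I|q(n)$. The sum of $w$ over disjoint subintervals of $I$ is at most $w(I)$.

By the Vitali covering lemma, at most $4w([-N,2N])/s$ integers in $[1,N]$ lie in an interval $I$ with $|I|\le N$ and $w(I)>s|I|$. Take expectations, use stationarity, and let $N\to\infty$. This gives
$$\mathbb P\Big(\sup_{I\ni0}\operatorname{ex}(R_I)/|I|>s\Big)\le Cq(n)/s .$$
The five suprema are independent, because $\tilde t$ is local. Each bounds the corresponding supremum for the wide strip. That supremum therefore exceeds $s$ with probability at most $(Cq(n)/s)^5$. ∎

Let $\mathcal N$ now denote the network of least-excess crossings of $m$-rectangles. The event $\{x\in\mathcal N\}$ belongs to $\mathcal F(Q(x,20m))$.

Costs are nonnegative, so by (4) the field $\Psi$ increases along a path by at most the excess. Lemmas 4(ii) and 6 therefore give the following.

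> **(Mon)** Let $Q,Q'$ be deterministic boxes whose union has diameter at most $\ell m$. Suppose every point of $Q'$ exceeds every point of $Q$ by at least $30m$ in both coordinates. Then
> $$\max_{\mathcal N\cap Q'}\Psi\le\min_{\mathcal N\cap Q}\Psi+Z .$$
> Here $Z\ge0$ and $\|Z\|_4\le C_\ell q(n)$, and $Z$ depends only on the weights within $30m$ of the coordinate rectangle spanned by $Q\cup Q'$.

For $z\in m\Lambda$, define the best *shortcut* near $z$:
$$Y_\ell(z)=\max\{(-\tilde t(\pi))^+:\ \pi\subset Q(z,\ell m)\text{ has both endpoints in }\mathcal N\}.$$
It is measurable for $\mathcal F(Q(z,(\ell+20)m))$. Fix $p\in(2,2/\beta)$.

**Lemma 7.** $\|Y_\ell(z)\|_p\le C_\ell\, q^*(n)$.

The idea is that a shortcut forces a drop of $\Psi$ which remains visible at larger scales, where there are many independent chances to find one.

*Proof.* Measure weights in units of $q^*(n)$, and let constants depend on $\ell$. In this proof an index $k$ refers to the objects built at scale $2^kn$, so $m_k=2^km$. Put
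$$Q_k^\pm=Q\big(z\pm(\ell+100)m_kv,\ 10m_k\big).$$
This box contains a path in $\mathcal N_{k+1}$ whose endpoints are at least $8m_k$ apart. By Lemma 4(i) it contains a point $x_k^\pm\in\mathcal N_k\cap\mathcal N_{k+1}$. Let $H_k=\Psi_k(x_k^-)-\Psi_k(x_k^+)$.

A path from $x$ to $y$ has $-\tilde t\le\Psi(x)-\Psi(y)$. So (Mon) gives $Y_\ell(z)\le H_0+Z(z)$, with $\|Z(z)\|_4\le C$.

To pass from $H_k$ to $H_{k+1}$, first replace $\Psi_k$ by $\Psi_{k+1}$ at $x_k^\pm$. This changes each value by at most $\max_{Q_k^\pm}|\varphi_{k+1}-\varphi_k|$. Then apply (Mon) at level $k+1$ to the pairs $(Q_{k+1}^-,Q_k^-)$ and $(Q_k^+,Q_{k+1}^+)$. These errors have mean at most $C2^{\beta k}$. They depend only on weights at distance at least $(\ell+30)m$ from $z$.

Summing, for every $k$ and every $z\in m\Lambda\cap Q(0,m_k)$,
$$Y_\ell(z)\le Z(z)+W_k(z)+O_k,\qquad O_k=\operatorname{osc}_{Q(0,(\ell+111)m_k)}\Psi_k. \tag{5}$$
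Here $W_k(z)\ge0$ is independent of $Y_\ell(z)$, and both $\mathbb EW_k(z)$ and $\mathbb EO_k$ are at most $C_02^{\beta k}$.

Let $s\ge1$ and $\theta=\mathbb P(Y_\ell(0)>s)$. We show $\theta\le Cs^{-2/\beta}$, which proves the lemma. Since $2/\beta<4$, we may assume that $\theta>0$ and that $\mathbb P(Z(z)>s/2)\le\theta/4$ for all $z$.

Put $N=\lceil1/(4\theta)\rceil$. Choose $k$ with $4^k\le C/\theta$ such that $m\Lambda\cap Q(0,m_k)$ contains points $z_1,\dots,z_N$ whose shortcuts are independent. The events
$$E_i=\{Y_\ell(z_i)>s,\ \ Z(z_i)\le s/2,\ \ W_k(z_i)\le2C_02^{\beta k}\}$$
have probability at least $\theta/4$, and their pairwise intersections have probability at most $\theta^2$. So their union has probability at least
$$N\theta/4-N(N-1)\theta^2/2\ge1/32 .$$
On the union, (5) gives $O_k\ge s/2-2C_02^{\beta k}$. Markov's inequality now gives $s\le C2^{\beta k}\le C\theta^{-\beta/2}$. ∎

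For $z\in m\Lambda$, let $\Delta(z)$ be the oscillation of $\Psi$ on $\mathcal N\cap Q(z,10m)$.

**Lemma 8.** *The variables $\Delta(0)/q^*(n)$, for $n$ large, are uniformly integrable.*

*Proof.* Again use $q^*(n)$ as the unit. Fix a power of two $L$, and let $V$ denote varying nonnegative errors with $\|V\|_2\le C_L$. Put $z_j=50jmv$ and choose $x_j\in\mathcal N\cap Q(z_j,10m)$. By (Mon), $\Delta(z_j)\le\Psi(x_{j-1})-\Psi(x_{j+1})+V$. Summing over odd $j$ gives
$$\sum_{i=1}^{L}\Delta(z_{2i-1})\le\Psi(x_0)-\Psi(x_{2L})+V .$$

Apply Lemma 4 to the least-*cost* crossings at scale $Lm$. It gives a path $\pi\subset Q(0,300Lm)$ from $Q(-200Lmv,5Lm)$ to $Q(200Lmv,5Lm)$ with $\mathbb E\operatorname{cost}(\pi)\le CL^\beta$, where $C$ does not depend on $L$.

This path meets $\mathcal N$ at a point $x$ within $5m$ of its start, and later at a point $y$ within $5m$ of its end. By (Mon) and (4),
$$\Psi(x_0)-\Psi(x_{2L})\le\Psi(x)-\Psi(y)+V\le\operatorname{cost}(\pi)+Y_{300L}(0)+V .$$
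By Lemma 7 the shortcut can be absorbed into $V$. Hence, by stationarity,
$$L\,\mathbb E(\Delta(0)-s)^+\le\mathbb E\Big(\sum_i\Delta(z_{2i-1})-s\Big)^+\le CL^\beta+C_L/s .$$
Divide by $L$. Take $L$ large, and then $s$ large. ∎

## 5. Crossings in the extreme directions are cheap

For $\{\xi,\xi'\}=\{\zeta,\eta\}$, define the tube with direction $\xi$
$$U^\xi(x;h,w)=\{x+s\xi+s'\xi':\ |s|\le h,\ |s'|\le w\}.$$
The point of the next lemma is that its constant does not depend on how thin the tube is.

**Lemma 9.** *For every $\delta\in(0,1)$ there is $C_\delta$ such that, for every $\varepsilon\in(0,1)$ and all large $n$,*
$$\mathbb P\big(\operatorname{cost}(U^\xi(0;m,\varepsilon m))>C_\delta\, q^*(n)\big)\le2\delta .$$

*Proof.* Let $\gamma$ be a geodesic from $0$ to $\lfloor T\xi\rfloor$.

*Step 1. Few pieces of $\gamma$ are expensive.* Let $x_0$ be the first vertex of $\gamma$ in $\mathcal N$. Let $x_{j+1}$ be the first vertex after $x_j$ that lies in $\mathcal N$ at distance at least $10m$ from $x_j$. This cuts $\gamma$ into *pieces* $\gamma_j$ and two leftover ends. By Lemma 4(i), applied to reversed paths where necessary, each of these stays within $16m$ of its start.

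The sum $\sum_j\tilde t(\gamma_j)$ telescopes. It equals $\tau(0,\lfloor T\xi\rfloor)-T\lambda(\xi)$, up to terms bounded by sums over boxes of fixed size at the two ends. Since $\mu(\xi)=\lambda(\xi)$, it is $o(T)$ in probability.

Proposition 3(d), applied to $Y_{20}$ with $\rho=m$, and Lemma 7 give
$$\textstyle\sum_j(-\tilde t(\gamma_j))^+\le Cq^*(n)T/m$$
with high probability. So the positive parts obey a bound of the same form. Call a piece *expensive* if $\tilde t(\gamma_j)>Mq^*(n)$. With high probability,
$$\#\{\text{expensive pieces}\}\le C_1T/(Mm). \tag{6}$$
Fix $M=4096\,C_1/\delta$.

For $x\in\mathbb Z^2$, let $A(x)$ be the event that some path $\pi\subset Q(x,40m)$ crosses $U^\xi(x;m,\varepsilon m)$ and has $\tilde t(\pi)\le2Mq^*(n)$. This event belongs to $\mathcal F(Q(x,41m))$, and its probability does not depend on $x$.

A crossing of this tube has diameter less than $10m$, so it cannot contain a whole piece. Hence a crossing contained in $\gamma$, away from the leftover ends, is covered by at most two consecutive pieces. If $A(x)$ fails, one of them is expensive.

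*Step 2. $\mathbb P(A(0))\ge1-\delta$ for large $n$.* Suppose not. Let $K$ be a power of two, chosen below, and put $\rho=128Km$ and $r=c_1\varepsilon m$ for a small constant $c_1$. Fix an $r$-net $\mathcal Y$ of $Q(0,\rho)$ with at most $C(K/\varepsilon)^2$ points.

Call $z\in\rho\Lambda$ *exceptional* if, for some $y\in z+\mathcal Y$, fewer than $\delta K/2$ of the independent events
$$A(\lfloor y+100im\xi\rfloor),\qquad 1\le i\le K, \tag{7}$$
fail. By Chernoff's bound this has probability at most $C(K/\varepsilon)^2e^{-\delta K/8}$.

Take the straight subpaths of Proposition 3(e), with precision $r/\rho$. Apply Proposition 3(d) to the indicator of being exceptional. If $K=K(\delta,\varepsilon)$ is large and then $n$ is large, with high probability at least $T/(4\rho)$ straight subpaths start in boxes $Q(z,\rho)$ with $z$ not exceptional.

For small $c_1$, each of these subpaths crosses all $K$ tubes in (7) for the net point nearest its start. Apart from boundedly many that meet the leftover ends, each therefore overlaps at least $\delta K/2$ expensive pieces. These pieces are distinct because the tubes are far apart. A piece overlaps at most two straight subpaths. So the number of expensive pieces is at least
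$$\frac{T}{4\rho}\cdot\frac{\delta K}{4}-O(1)=\frac{\delta T}{2048\,m}-O(1).$$
This contradicts (6) as $T\to\infty$.

*Step 3.* On $A(0)$, identity (4) bounds the cost of the tube by $2Mq^*(n)+\operatorname{osc}_{Q(0,40m)}\Psi$. Conclude by (3) and Markov's inequality. ∎

**Lemma 10.** *For fixed $\ell\ge1$ and $\kappa>0$,*
$$\sup_{x\in\mathbb R^2}\mathbb P\big(\operatorname{cost}(U^\xi(x;\ell m,m))>\kappa\, q^*(n)\big)\longrightarrow0\qquad(n\to\infty).$$

*Proof.* Let $L$ be a large power of two. Apply Lemma 9 at scale $Ln$ with $\varepsilon=1/(2L)$. For large $n$, with probability at least $1-2\delta$, the tube $U^\xi(0;Lm,m/2)$ has a crossing of cost at most $C_\delta L^\beta q^*(n)$.

This crossing contains edge-disjoint crossings of $N=\lfloor L/(3\ell)\rfloor$ fixed $\mathbb Z^2$-translates of $U^\xi(x;\ell m,m)$, centered within $O(1)$ of the points $3i\ell m\xi$, $0\le i<N$. Costs are nonnegative, so at most $C_\delta L^\beta/\kappa$ of these translates cost more than $\kappa q^*(n)$.

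By stationarity, the probability in the statement is at most $2\delta+C_\delta L^\beta/(\kappa N)$. Let $n\to\infty$, then $L\to\infty$, then $\delta\to0$. ∎

## 6. Contraction and proof of the theorems

**Proposition 11.** *There is a power of two $K_0$ such that $q(K_0n)/q^*(n)\to0$.*

*Proof.* We treat rows; columns are identical. We zigzag along cheap crossings in the directions $\zeta$ and $\eta$, and use a least-excess crossing wherever these are unavailable.

*Geometry.* Write $u_1=\alpha\zeta+\alpha'\eta$ with $\alpha,\alpha'>0$. For integers $h\ge100$ and $\ell$, put $o_j=jhmu_1$ and
$$H=\mathbb Ru_1+[0,m]u_2,\qquad P_j=U^\zeta(o_j;\ell m,m),\qquad P'_j=U^\eta\big(\tfrac12(o_j+o_{j+1});\ell m,m\big).$$
The axis of $P_j'$ meets the axis of $P_j$ at $o_j+\frac12h\alpha m\zeta$. It later meets the axis of $P_{j+1}$ at $o_{j+1}-\frac12h\alpha m\zeta$. So we can fix $h$, and then $\ell$, independently of $n$, such that the following hold with gaps of at least $m$.

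* The tube $P_j$ passes fully through $P'_{j-1}$, $H$ and $P'_j$, in this order.
* The tube $P'_j$ passes fully through $P_j$ and then $P_{j+1}$.
* $P_j\cap H\subset Q(o_j,hm/4)$.

Fix $K_0$ so that all these sets lie within $K_0n/4$ of the line $\mathbb Ru_1$.

Let $\kappa>0$. Call $j$ *good* if $P_j$, $P_j'$ and $P_{j+1}$ each have cost at most $\kappa q^*(n)$, and *bad* otherwise. By Lemma 10, $\mathbb P(j\text{ is bad})\to0$. Split $\{0,\dots,J-1\}$ into maximal good and bad runs.

*A good run $\{i,\dots,k-1\}$.* Follow the least-cost crossings of $P_i,P'_i,\dots,P_k$ from $P_i\cap H$ to $P_k\cap H$. The cost is at most $3\kappa q^*(n)(k-i)$.

*A bad run $\{i,\dots,k-1\}$.* Let $R$ be the $m$-rectangle in $H$ from $o_{i-1}$ to $o_{k+1}$. Its least-excess crossing meets $\mathcal N$ at a point $x$ within $5m$ of its start and at a point $y$ within $5m$ of its end. Between these points it crosses $P_i\cap H$ and then $P_k\cap H$. By (4), the cost of this portion is at most $\operatorname{ex}(R)+\Psi(x)-\Psi(y)$.

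Consecutive boxes $Q(z,10m)$, for $z\in m\Lambda\cap[o_{i-1},o_{k+1}]$, share a point of $\mathcal N$. So $\Psi(x)-\Psi(y)$ is at most the sum of $\Delta(z)$ over these $z$. Also $|R|\le3h(k-i)$, and $\operatorname{ex}(R)\le|R|\,\mathcal M(o_j)$ for each $j$ in the run. The cost is therefore at most $\sum_{j=i}^{k-1}V_j$, where
$$V_j=3h\,\mathcal M(o_j)+\sum_{z\in m\Lambda\cap[o_{j-1},o_{j+2}]}\Delta(z).$$
By Lemmas 6 and 8, the variables $V_j/q^*(n)$ are uniformly integrable. Hence $\mathbb E[V_j;\,j\text{ bad}]=o(q^*(n))$.

*Concatenation.* The paths of adjacent runs cross the same parallelogram $P_i\cap H$ in transverse directions, so they join. We obtain a path from $Q(o_0,hm)$ to $Q(o_J,hm)$ that stays within $K_0n/2$ of $\mathbb Ru_1$. Its mean cost is at most $J(3\kappa+o(1))q^*(n)$, uniformly in $J$.

Given a row $R'$ of scale $K_0n$, some $J\le C|R'|$ makes this path cross a fixed lattice translate of $R'$. Thus
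$$\mathbb E\operatorname{cost}(R')/|R'|\le C(\kappa+o(1))\,q^*(n),$$
with $C$ independent of $\kappa$. Let $n\to\infty$ and then $\kappa\to0$. ∎

*Proof of Theorems 1 and 2.* By Proposition 11, for all large $n$,
$$q^*(K_0n)=\sup_k2^{-\beta k}q(K_02^kn)\le K_0^{-4}\sup_k2^{-\beta k}q^*(2^kn)=K_0^{-4}q^*(n).$$
Iterating gives $q(K_0^jn)\le K_0^{-4j}q^*(n)$. For large $j$ this contradicts Proposition 3(c). ∎

## 7. Proof of Proposition 3

### (a) The cocycle

In LPP take $B=-B^\xi$ from (Q6), with $\xi$ in the interior of the flat segment. By the recovery identity, both steps out of a vertex have nonnegative cost and one has cost zero.

In FPP we use the averaging construction of [DH]. Let $\mathcal H_s=\{x\in\mathbb Z^2:\lambda(x)\ge s\}$, and put
$$B_s(x,y)=\tau(x,\mathcal H_s)-\tau(y,\mathcal H_s),\qquad f(s)=\mathbb E\tau(0,\mathcal H_s).$$
Since $\lambda\le\mu$ with equality at $u_1$, (Q1) gives $f(s)/s\to1$. Also $\mathbb EB_s(x,y)=f(s-\lambda(x))-f(s-\lambda(y))$. The average of this over $s\in[0,S]$ tends to $\lambda(y-x)$.

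Average the laws of $(t,B_s)$ over $s\in[0,S]$, and take a subsequential limit as $S\to\infty$. The bound $|B_s|\le\tau$ gives tightness, convergence of the means, and nonnegativity of costs. The limit is stationary because a translation only shifts $s$.

A geodesic from $x$ to $\mathcal H_s$ has zero $B_s$-cost. The existence of a zero-cost self-avoiding path from $x$ to the boundary of a fixed box is a closed condition, so it passes to the limit.

### A truncation estimate for LPP

Mark sites independently with probability $\theta$, and let $N$ be the largest number of marks on a path in a box of side $r$. Counting increasing sequences gives $\mathbb P(N\ge k)\le(Cr^2\theta/k^2)^k$. Hence, for $2<p'<p_0$,
$$\|N\|_{p'}\le C\big(r\theta^{1/2}+(r^2\theta)^{1/p'}\big).$$
Apply this to the marks $\{\omega_x>s\}$ and integrate over $s\ge b\ge1$. With the maximum taken over paths in the box,
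$$\Big\|\max_\pi\sum_{x\in\pi}(\omega_x-b)^+\Big\|_{p'}\le C\big(rb^{1-p_0/2}+r^{2/p'}\big). \tag{8}$$

Let $G^b$ and $g^b$ correspond to the weights $\omega\wedge b$. By (8), $0\le g(x)-g^b(x)\le Cb^{1-p_0/2}|x|_1$. Changing one antidiagonal of weights changes $G^b$ by at most $b$. By the bounded differences inequality, $G^b(x,y)$ is subgaussian about its mean with variance proxy $b^2|y-x|_1$.

### (b) The upper bound

Let $A$ be a large fixed power of two and $x=nu_i/A$. It suffices to find a path from $0$ to $x$ inside $Q(0,n/2)$ with mean weight at most $\mu(x)+Cn^\beta$. Its mean cost is then at most $Cn^\beta$, and we concatenate $A|R|$ such paths along the midline of $R$.

*FPP.* Take a shortest lattice path from $0$ to $x$. Replace each edge by the lighter of itself and a fixed three-edge detour, and call the total weight $S$. The summands have finite variance and finite range of dependence. So $\mathbb ES\le Cn/A$ and $\operatorname{Var}S\le Cn$.

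For large $A$, (Q2) and Chebyshev's inequality show that the geodesic leaves $Q(0,n/2)$ with probability at most $C/n$. On that event use the modified path instead. This adds at most $\|S\|_2(C/n)^{1/2}\le Cn^{1/2}$ to the mean. Now (Q3) gives the claim with $\beta=2/3$.

*LPP.* Confinement is automatic for large $A$. Put $b=n^{1/4}$ and $e=e_1-e_2$. A path from $0$ to $y+e$ meets every path from $e$ to $y$. Exchanging their tails gives
$$\mathbb EG^b(0,y+e)+\mathbb EG^b(0,y-e)\le2\,\mathbb EG^b(0,y).$$
So the mean is concave on antidiagonals.

Decompose a path from $0$ to $kx$ according to its positions at multiples of $|x|_1$ steps. This writes $G^b(0,kx)$ as a maximum of at most $(Cn)^k$ sums. By concavity each sum has mean at most $k\,\mathbb EG^b(0,x)$, and each has variance proxy $Cknb^2$. Therefore
$$\mathbb EG^b(0,kx)\le k\,\mathbb EG^b(0,x)+Ckb\sqrt{n\log n}.$$
Divide by $k$, let $k\to\infty$, and use the bound on $g-g^b$. This gives $g(x)\le\mathbb EG(0,x)+Cn^\beta$ for some $\beta\in(1/2,1)$.

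### (c) The lower bound

This is the only step that uses the percolation-cone condition (2). It is a change-of-measure argument in the spirit of [C].

Suppose $q(n)<n^{-3}$ along a sequence $n\to\infty$. Put $T=n^6$, $R=[0,T]u_1+[0,n]u_2$ and $R'=R+2nu_2$. Let $X$ be the minimum of $t(\pi)-\lambda(\text{displacement of }\pi)$ over crossings of $R$. Define $X'$ likewise for $R'$. These two variables are i.i.d.

The mean oscillation of $F$ on a box of radius $4n$ is at most $Cn^2$. Also $\mathbb E\operatorname{cost}(R)$ and $\mathbb E\operatorname{cost}(R')$ are at most $n^5q(n)\le n^2$. So both $X$ and $X'$ are within $Cn^2$ of $F(Tu_1)$ in $L^1$. Hence
$$\mathbb E|X-\mathbb EX|\le\mathbb E|X-X'|\le Cn^2. \tag{9}$$
The variable $F(Tu_1)$ is centered and at most $\tau(0,Tu_1)-T\mu(u_1)$, so it is $o(T)$ in $L^1$. The crossing $\pi$ that attains $X$ therefore has $t(\pi)=T\mu(u_1)+o(T)$ in probability.

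We claim that for some $b>a$, with probability tending to one, $\pi$ contains at least $cT$ weights larger than $b$.

* In LPP choose $a<b<\mu(u_1)/|u_1|_1$, using (2). The path has $T|u_1|_1+O(n)$ weights, all nonpositive, and the claim follows by averaging.
* In FPP, (2) shows that the law is nondegenerate. Choose $b>a$ with $\mathbb P(t_e>b)>0$, and put $\hat t_e=t_e+\mathbf 1\{t_e>b\}$, as in [DHHX]. By (2) and (Q4), $\hat\mu(u_1)>\mu(u_1)$. Joining the ends of $\pi$ to $0$ and $Tu_1$ shows that $\hat t(\pi)\ge T\hat\mu(u_1)-o(T)$ in probability. Subtracting $t(\pi)$ proves the claim.

The variable $X$ depends on at most $CTn$ weights. Independently with probability $s=c_0(Tn)^{-1/2}$, replace each of them by the minimum of itself and an independent copy. The new marginal law has density between $1-s$ and $1+s$ with respect to the old one. So the $\chi^2$-divergence of the product laws is at most $(1+s^2)^{CTn}-1$. For small $c_0$, their total variation distance is at most $1/10$.

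Fix $b'\in(a,b)$. Each weight on $\pi$ that exceeds $b$ drops by at least $b-b'$ with probability at least $s\,\mathbb P(t\le b')$, independently. So, with probability tending to one, $X$ decreases by at least $cTs=c'n^{5/2}$.

By (9), however, $X$ lies within $n^{9/4}$ of $\mathbb EX$ with probability tending to one. The modified variable lies in the same interval with probability at least $9/10-o(1)$. This is a contradiction.

### (d) Sums along a geodesic

The bound $C_p\|X_0\|_p$ in (Q5) extends to identically distributed variables $X_z$, $z\in\rho\Lambda$, that are measurable for $\mathcal F(Q(z,40\rho))$. To see this, split the sites into residue classes modulo $100\rho\Lambda$, and complete each class to an i.i.d. field.

The set $\mathcal A=\{z\in\rho\Lambda:\gamma\text{ meets }Q(z,\rho)\}$ is connected and contains $0$. In LPP, $|\mathcal A|\le CT/\rho$ and boundedly many of the subpaths start in each box. So (Q5) finishes the proof.

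In FPP call $z$ *regular* if both of the following hold.

1. Every path starting in $Q(z,\rho)$ needs weight at least $c\rho$ to reach distance $\rho/2$ from its start.
2. Some circuit in $Q(z,4\rho)\setminus Q(z,2\rho)$ surrounds $Q(z,2\rho)$ and has weight at most $C\rho$.

This event is local, and it fails with probability at most $Ce^{-c\rho}$. For the first condition use (Q2). For the second, apply Markov's inequality to each of $c\rho$ disjoint deterministic circuits of length at most $C\rho$.

The boundedly many $z$ for which $Q(z,4\rho)$ contains an endpoint of $\gamma$ contribute a tight amount as $T\to\infty$. We ignore them.

At any other regular $z\in\mathcal A$, the geodesic collects weight at least $c\rho$ inside $Q(z,2\rho)$. It collects at most $C\rho$ between its first and last visits to the circuit. So at most $C$ of the subpaths start in $Q(z,\rho)$. In any box, at most $C\rho^2$ of them start.

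By (Q5), for large $\rho$ at least half the sites of $\mathcal A$ are regular, with high probability. Since $t(\gamma)\le CT$ with high probability, it follows that $|\mathcal A|\le CT/\rho$. Now apply (Q5) to
$$X_z=C\big(1+\rho^2\mathbf 1\{z\text{ is not regular}\}\big)Y_z .$$
Hölder's inequality gives $\|X_z\|_{p'}\le C\|Y_0\|_p$ for fixed $p'\in(2,p)$, which proves (d).

### (e) Straightness

Fix a power of two $J\ge3/\varepsilon$ and put $r=\rho/J$. Cut $\gamma$ each time it first reaches distance $r$ from the previous cut. Let $d_k$ be the displacements of the complete pieces, so that $r\le\|d_k\|\le r+1$.

For $z\in r\Lambda$, let $Y_z$ be the maximum of $(\mu(y-x)-t(\pi))^+$ over all $x,y$ and all paths $\pi\subset Q(z,3r)$ from $x$ to $y$. Then $\|Y_0\|_{p'}=o(r)$ for some $p'>2$.

* In FPP, $Y_0\le Cr$. Moreover $Y_0/r\to0$ in probability, by (Q1) at the points of a fine finite net and the triangle inequality.
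* In LPP, take $b=r^{1/4}$. Use (8), the inequality $\mathbb EG^b(x,y)\le g(y-x)$, and the subgaussian bound for the $O(r^4)$ pairs $x,y$.

Consider the measure $\nu=T^{-1}\sum_k\|d_k\|\,\delta_{d_k/\|d_k\|}$ on the unit sphere. Apply (d) at scale $r$ to the constant $1$ and to $Y_z$, and recall that $t(\gamma)=T\lambda(\xi)+o(T)$. With high probability, $\nu$ has mass at most $C$ and
$$\int x\,d\nu=\xi+O(r/T),\qquad 0\le\int(\mu-\lambda)\,d\nu\le\epsilon_r,$$
where $\epsilon_r\to0$ as $r\to\infty$.

Any weak limit of such measures, as $r\to\infty$ and $T/r\to\infty$, is supported in the cone $\{\mu=\lambda\}$ and satisfies $\int x\,d\nu=\xi$. Since $\xi$ spans an extreme ray of this cone, the limit is $\delta_\xi$.

By compactness, for large $r$ the following holds with high probability. There are at least $0.9\,T/r$ pieces, and at most $T/(10Jr)$ of them have $\|d_k-r\xi\|>r/J$. Group the pieces into consecutive blocks of $J$. At least $T/(2\rho)$ blocks contain no such piece. Each of these blocks is straight with error at most $3r\le\varepsilon\rho$. ∎

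## References

[AB] S. Armstrong, A. Bou-Rabee, *Curvature and variance in lattice first-passage percolation*, manuscript (2026), github.com/nitromannitol/FPP-variance.

[AD] A. Auffinger, M. Damron, Differentiability at the edge of the percolation cone and related results in first-passage percolation, *Probab. Theory Related Fields* 156 (2013).

[ADH] A. Auffinger, M. Damron, J. Hanson, *50 Years of First-Passage Percolation*, AMS, 2017.

[BK] J. van den Berg, H. Kesten, Inequalities for the time constant in first-passage percolation, *Ann. Appl. Probab.* 3 (1993).

[C] S. Chatterjee, A general method for lower bounds on fluctuations of random variables, *Ann. Probab.* 47 (2019).

[CD] J. T. Cox, R. Durrett, Some limit theorems for percolation processes with necessary and sufficient conditions, *Ann. Probab.* 9 (1981).

[DH] M. Damron, J. Hanson, Busemann functions and infinite geodesics in two-dimensional first-passage percolation, *Comm. Math. Phys.* 325 (2014).

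[DHHX] M. Damron, J. Hanson, C. Houdré, C. Xu, Lower bounds for fluctuations in first-passage percolation for general distributions, arXiv:1810.08270.

[DK] M. Damron, N. Kubota, Rate of convergence in first-passage percolation under low moments, *Stochastic Process. Appl.* 126 (2016), arXiv:1406.3105.

[DL] R. Durrett, T. Liggett, The shape of the limit set in Richardson's growth model, *Ann. Probab.* 9 (1981).

[GRS] N. Georgiou, F. Rassoul-Agha, T. Seppäläinen, Stationary cocycles and Busemann functions for the corner growth model, *Probab. Theory Related Fields* 169 (2017), arXiv:1510.00859.

[JRS] C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.

[K] H. Kesten, Aspects of first passage percolation, *Lecture Notes in Math.* 1180 (1986).

[Mar] R. Marchand, Strict inequalities for the time constant in first passage percolation, *Ann. Appl. Probab.* 12 (2002).

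[M1] J. B. Martin, Linear growth for greedy lattice animals, *Stochastic Process. Appl.* 98 (2002).

[M2] J. B. Martin, Limiting shape for directed percolation models, *Ann. Probab.* 32 (2004).

[O] OpenAI, *Strict convexity and differentiability of the planar exponential first-passage limit shape*, preprint (24 September 2026), github.com/openai/math.
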